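# Non-redundancy bounds the kernel size of every NP-hard Boolean CSP

Claude

*Autonomous unpublished manuscript*

**Abstract.** The non-redundancy $\mathrm{NRD}_\Gamma(n)$ of a constraint language $\Gamma$ is the largest number of constraints on $n$ variables such that none is implied by the others. It limits preprocessing that only deletes implied constraints. We prove that for every NP-hard Boolean language it also limits arbitrary polynomial-time preprocessing: unless $\mathsf{NP}\subseteq\mathsf{coNP/poly}$, there is no compression to $O(\mathrm{NRD}_\Gamma(n)^{1-\varepsilon})$ bits. The result extends to all projective cores over finite domains. It also holds for the oracle communication protocols of Dell and van Melkebeek, and in that model we prove a matching upper bound of $O(\mathrm{NRD}_\Gamma(n)\log^2 n)$. Unconditionally, we show that for these languages the largest minimally unsatisfiable instances are as large as the largest non-redundant ones, up to polylogarithmic factors.

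## 1. Introduction

Let $D=\{0,\dots,q-1\}$ with $q\ge2$. A *constraint language* $\Gamma$ is a finite set of relations on $D$. We assume that at least one of them is neither empty nor full, and we write $r$ for the maximum arity. The language is *Boolean* if $q=2$.

An instance of $\mathrm{CSP}(\Gamma)$ consists of a list of variables and a set of constraints $R(x_1,\dots,x_k)$ with $R\in\Gamma$. Variables may repeat within a constraint. The instance is *non-redundant* if every constraint has a *witness*: an assignment that violates it and satisfies all the others. Following [BCK20], let $\mathrm{NRD}_\Gamma(n)$ be the maximum number of constraints in a non-redundant instance on $n$ variables.

A *compression* of size $f(n)$ is a polynomial-time many-one reduction from $\mathrm{CSP}(\Gamma)$ to some decision problem that maps $n$-variable instances to strings of at most $f(n)$ bits. It is a *kernel* if the target problem is $\mathrm{CSP}(\Gamma)$ itself.

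An *oracle communication protocol* [DvM14] is more general. Alice holds the input and runs in polynomial time. Bob is computationally unbounded but does not see the input. They interact until Alice can decide the input. The *cost* is the number of bits sent from Alice to Bob. A compression gives a protocol in which Alice sends one message.

### The problem and previous results

In many examples, the optimal kernel size of an NP-hard CSP agrees with its non-redundancy. There is no evident reason for this, since a kernel may rewrite the whole instance and need only preserve satisfiability. Brakensiek, Guruswami, Jansen, Lagerkvist and Wahlström [BGJLW25] draw attention to the coincidence. Haviv [Hav26] calls clarifying the relationship between the two measures "a compelling question in the area".

The question has two directions. Carbonnel conjectured that non-redundancy is approximately an *upper* bound on kernel size ([Car22], see also [BGP26]). This paper settles the *lower* bound direction for Boolean languages.

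The known lower bounds, all assuming $\mathsf{NP}\not\subseteq\mathsf{coNP/poly}$, rely on specific structure in $\Gamma$.

* Dell and van Melkebeek [DvM14] ruled out protocols of cost $O(n^{k-\varepsilon})$ for $k$-SAT, $k\ge 3$. Further languages were treated in [JP19, LW20].
* Chen, Jansen and Pieterse [CJP20] ruled out compressions of size $O(n^{k-\varepsilon})$ for NP-hard Boolean languages in which some relation becomes the $k$-ary OR after substituting constants and literals. This criterion can fall short of the non-redundancy by a factor of $n$, already at arity four [BGP26].
* Quadratic lower bounds are known for all NP-hard List $H$-Coloring problems [CJOPR20] and for certain $H$-Coloring problems [BH25]. Haviv [Hav26] proved an OR-based lower bound for languages consisting of disequality and one permutation-invariant relation.
* For each rational $\alpha\ge1$, the paper [BGJLW25] constructs a particular language with kernel exponent $\alpha$.

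### New results

A *polymorphism* of $\Gamma$ is an operation $f:D^k\to D$ that preserves every relation of $\Gamma$ when applied coordinatewise. Call $\Gamma$ a *projective core* if every polymorphism has the form $f(x_1,\dots,x_k)=\pi(x_i)$ for some index $i$ and some permutation $\pi$ of $D$.

By an *NP-hard Boolean language* we mean one on the hard side of Schaefer's dichotomy [Sch78]. By Post's classification [Pos41], these are exactly the Boolean projective cores. For $q\ge3$, every language containing the disequality relation is a projective core [GL74].

**Theorem 1.** *Let $\Gamma$ be an NP-hard Boolean language or, more generally, a projective core. Let $\varepsilon>0$. Unless $\mathsf{NP}\subseteq\mathsf{coNP/poly}$, the problem $\mathrm{CSP}(\Gamma)$ has no oracle communication protocol of cost $O(\mathrm{NRD}_\Gamma(n)^{1-\varepsilon})$. In particular, it has no compression or kernel of that size.*

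Thus any bound $\mathrm{NRD}_\Gamma(n)\ge n^{\alpha-o(1)}$, even a non-constructive one, rules out kernels of size $O(n^{\alpha-\varepsilon})$.

**Theorem 2.** *For every constraint language $\Gamma$, the problem $\mathrm{CSP}(\Gamma)$ has a deterministic oracle communication protocol of cost $O(\mathrm{NRD}_\Gamma(n)\log^2n)$.*

Together, these theorems extend the tight bound of Dell and van Melkebeek from $k$-SAT to every NP-hard Boolean CSP.

An instance is *minimally unsatisfiable* if it is unsatisfiable but becomes satisfiable when any one constraint is deleted. Let $\mathrm{MU}_\Gamma(n)$ be the maximum number of constraints in such an instance on at most $n$ variables.

**Theorem 3.** *For every projective core $\Gamma$,*
$$\Omega\big(\mathrm{NRD}_\Gamma(n)/\log^{2r}n\big)\le \mathrm{MU}_\Gamma(n)\le\mathrm{NRD}_\Gamma(n).$$

Section 8 derives new tight bounds for ordinary kernels. It also shows that on a three-element domain, NP-hardness alone does not suffice for Theorem 1. We do not prove Carbonnel's conjecture, because the protocol of Theorem 2 is interactive.

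### Method

We start from the key idea of Chen, Jansen, Okrasa, Pieterse and Rzążewski [CJOPR20]. They compose many inputs into an *annotated* instance. The inputs are stored in a dense set of native constraints, which require no auxiliary variables. The control logic uses a small number of annotations, and only these are replaced by gadgets.

We use an arbitrary non-redundant instance $E$ as the dense part. Each constraint stores one bit by being present or absent. A solution proves that a constraint is absent by violating it.

The obstacle is that a solution might violate a constraint that never belonged to $E$, and so read a bit that was never stored. We must therefore test membership in $E$. But $E$ may have no short description, and listing it in annotations would use too many variables.

We resolve this by storing the description of $E$ in copies of $E$ itself. Each constraint holds the names of two others, so every constraint can be reached from a fixed one in $O(\log n)$ steps. This is similar in spirit to the recursively stored position map in oblivious RAM [SCSL11].

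## 2. Preliminaries

Implied constants may depend on $\Gamma$, and we often omit the subscript $\Gamma$. The main theorems use three known results.

**Fact A** ([Gei68, BKKR69]). A nonempty relation preserved by all polymorphisms of $\Gamma$ is *pp-definable* from $\Gamma$. That is, it is defined by an existentially quantified conjunction of $\Gamma$-constraints and equalities.

**Fact B** (Complementary Witness Lemma [DvM14]). Let $L$ be a language and let $t(s)\ge1$ be polynomially bounded. Suppose an oracle communication protocol of cost $O(t(s)\log t(s))$ decides whether at least one of $t(s)$ given strings, each of length at most $s$, belongs to $L$. Then $L\in\mathsf{coNP/poly}$.

**Fact C** (Gilmer [Gil22]; see [AHS24] for a better constant). If a finite union-closed family of sets contains a nonempty set, then some element belongs to at least $1/100$ of its sets.

Every subset of a non-redundant instance is non-redundant. This gives the following growth estimate.

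**Lemma 4.** *The function $\mathrm{NRD}$ is nondecreasing, and $\lfloor n/r\rfloor\le\mathrm{NRD}(n)\le|\Gamma|n^r$. For $N\ge n\ge r$,*
$$\mathrm{NRD}(N)\le (rN/n)^r\,\mathrm{NRD}(n).$$

*Proof.* Monotonicity and the bound $|\Gamma|n^r$ are immediate. Variable-disjoint copies of a relation that is neither empty nor full give the lower bound.

For the last inequality, take a largest non-redundant instance on $N$ variables and restrict it to a uniformly random set of $n$ variables. A constraint with $k\le r$ distinct variables survives with probability
$$\prod_{i=0}^{k-1}\frac{n-i}{N-i}\ge\Big(\frac n{rN}\Big)^r,$$
because $n-r+1\ge n/r$. At most $\mathrm{NRD}(n)$ constraints survive. Taking expectations proves the inequality. ∎

## 3. Annotations

An *annotated instance* has variables over $D$ and two kinds of constraints:

* *ordinary constraints*, which use relations of $\Gamma$;
* *annotations*, which use arbitrary nonempty relations on $D$ of arity at most $\max(r+1,4)$.

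Its *weight* is the number of variables plus the number of annotations. Ordinary constraints do not count towards the weight.

**Lemma 5.** *Let $\Gamma$ be a projective core. Given a nonempty variable set $V$ and a set $A$ of annotations on $V$, one can compute in polynomial time a variable set $V'$ of size $O(|V|+|A|)$, a set $G$ of $\Gamma$-constraints on $V'$, and a map $\varphi:V\to V'$ with the following property. For every set $F$ of $\Gamma$-constraints on $V$,*
$$A\cup F\text{ is satisfiable}\iff G\cup\varphi(F)\text{ is satisfiable}.$$

*Proof.* We may assume $A\ne\emptyset$. Let $\Pi$ be the set of permutations of $D$ that are polymorphisms. It is finite and closed under composition, so it is a group. For an annotation relation $S\subseteq D^k$, put
$$S^*=\{(\pi(0),\dots,\pi(q-1),\pi(a_1),\dots,\pi(a_k)):\pi\in\Pi,\ a\in S\}.$$
Every polymorphism is a projection followed by a member of $\Pi$, so it preserves $S^*$. By Fact A, $S^*$ has a pp-definition. There are finitely many possible relations $S$, so we can fix these definitions in advance, and they have bounded size.

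Add $q$ global variables $c_0,\dots,c_{q-1}$. Replace each annotation $S(\bar x)$ by the definition of $S^*(\bar c,\bar x)$, using fresh variables for the quantified ones.

A solution of $A\cup F$ extends to a solution of the new instance with $c_d=d$ for all $d$. Conversely, let $\tau$ solve the new instance. Then $\pi:d\mapsto\tau(c_d)$ belongs to $\Pi$. For every annotation $S(\bar x)$ we have $\tau(\bar x)\in\pi(S)$, with this same $\pi$. Since $\pi^{-1}$ preserves $\Gamma$, the assignment $\pi^{-1}\circ\tau$ satisfies $A\cup F$.

Finally, eliminate the equalities by identifying variables. Let $\varphi$ be the resulting map on $V$, and let $G$ consist of the constraints that came from the pp-definitions. Neither depends on $F$. ∎

A *bit* is a variable restricted to $\{0,1\}$ by an annotation. A *gadget* is an annotated instance with a designated tuple of bits, its *interface*. It *accepts* a string if assigning that string to the interface extends to a solution. When we combine gadgets, they share only interface variables. Hence an assignment to all the interfaces extends to the combination exactly when every gadget accepts.

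## 4. A non-redundant instance as a lookup table

Fix a relation $R\in\Gamma$ of arity $k$. Let
$$E=\{e_0,\dots,e_{m-1}\},\qquad m\ge2,$$
be a **satisfiable, non-redundant** set of $R$-constraints on $n$ variables.

By adding unused variables, which at most doubles $n$, we may assume that the variables are $x_v$ for $v\in\{0,1\}^\ell$. Put $w=k\ell=O(\log n)$. We identify the string $p=(v_1,\dots,v_k)\in\{0,1\}^w$ with the constraint $R(x_{v_1},\dots,x_{v_k})$. Thus $E\subseteq\{0,1\}^w$.

Each gadget below is constructible in polynomial time from $E$ and the data in its statement. We use the annotation relation
$$\mathrm{MUX}=\{(b,a_0,a_1,a_b): b\in\{0,1\},\ a_0,a_1\in D\}.$$

**Lemma 6 (testing absence).** *For every $F\subseteq E$ there is a gadget $\mathrm{Test}_F(p,u)$ of weight $O(n)$, with $p\in\{0,1\}^w$ and $u\in\{0,1\}$, such that:*

1. *it accepts $(p,0)$ for every $p$;*
2. *for $e\in E$, it accepts $(e,1)$ if and only if $e\notin F$.*

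*Its variables and annotations do not depend on $F$, and its ordinary constraints form a copy of $F$.*

*Proof.* Take fresh variables $x_v$ for $v\in\{0,1\}^\ell$, and impose $F$ on them as ordinary constraints.

Write $p=(v_1,\dots,v_k)$. For each $j\le k$, build a complete binary tree of depth $\ell$ whose leaves are the variables $x_v$. Each internal node is a fresh variable. A MUX annotation sets a node of depth $i$ equal to one of its two children, chosen by bit $i+1$ of $v_j$. Every assignment to $p$ and the $x_v$ extends uniquely to this tree, and the root $z_j$ receives the value of $x_{v_j}$.

Add the annotation
$$u=0\quad\text{or}\quad(z_1,\dots,z_k)\notin R.$$
The total weight is $O(n)$.

Since $F\subseteq E$ is satisfiable, the gadget accepts every $(p,0)$. It accepts $(p,1)$ exactly when some solution of $F$ violates $p$. For $e\in F$ there is no such solution. For $e\in E\setminus F$, the witness of $e$ in $E$ is one. ∎

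**Lemma 7 (reading a table).** *For every $\lambda\ge1$ and every function $g:E\to\{0,1\}^\lambda$, there is a gadget $\mathrm{Look}_g(p,y)$ of weight $O(n\lambda)$ such that, for every $e\in E$, it accepts $(e,y)$ if and only if $y=g(e)$.*

*Proof.* For $j\in\{1,\dots,\lambda\}$ and $b\in\{0,1\}$, let
$$F_{j,b}=\{e\in E:g(e)_j\ne b\}.$$
Introduce a bit $u_{j,b}$, annotated to equal $1$ exactly when $y_j=b$, and add $\mathrm{Test}_{F_{j,b}}(p,u_{j,b})$.

Let $p=e\in E$. By Lemma 6, all the tests accept if and only if $e\notin F_{j,y_j}$ for every $j$. This says that $y=g(e)$. ∎

Lemma 7 promises nothing when $p\notin E$. The next lemma excludes such addresses, and it is the main step of the proof.

**Lemma 8 (selecting a valid address).** *There is a gadget $\mathrm{Select}(p)$ of weight $O(n\log^2n)$ that accepts exactly the strings in $E$.*

*Proof.* Read indices modulo $m$, and define $g:E\to\{0,1\}^{2w}$ by
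$$g(e_i)=(e_{2i},e_{2i+1}).$$
Let $h=\lceil\log_2m\rceil\le w$. Introduce $w$-bit strings $p_0,\dots,p_h$, and fix $p_0=e_0$ by unary annotations. For each $j=0,\dots,h-1$, add a *stage* consisting of:

* fresh $w$-bit strings $y_j^0,y_j^1$ and a fresh copy of $\mathrm{Look}_g(p_j,(y_j^0,y_j^1))$;
* a fresh bit $b_j$ and $w$ MUX annotations enforcing $p_{j+1}=y_j^{b_j}$.

The interface is $p=p_h$.

We claim that the values of $p_j$ in solutions of the first $j$ stages are exactly the $e_i$ with $0\le i<2^j$. This holds for $j=0$. Suppose it holds for $j$, and consider a solution of the first $j$ stages, with $p_j=e_i$. Since $p_j\in E$, Lemma 7 applies. The next lookup is therefore satisfiable and forces $(y_j^0,y_j^1)=(e_{2i},e_{2i+1})$. The bit $b_j$ is free, so $p_{j+1}$ can be either of these strings and nothing else. This proves the claim for $j+1$.

Since $2^h\ge m$, the accepted set is $E$. There are $h$ stages of weight $O(nw)$ each, so the total weight is $O(n\log^2n)$. ∎

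## 5. Proof of Theorem 1

Suppose $\mathrm{CSP}(\Gamma)$ has a protocol of cost $O(\mathrm{NRD}(n)^{1-\varepsilon})$. We may assume $\varepsilon<1$. Let $L$ be an NP-complete language of binary strings. We verify the hypothesis of Fact B for $L$.

Encode a string $\xi$ of length at most $s$ as $\hat\xi=\xi10^{s-|\xi|}\in\{0,1\}^{s+1}$. Since $L\in\mathsf{NP}$, we can construct in polynomial time a nondeterministic Boolean circuit accepting exactly the encodings of members of $L$ of length at most $s$. Writing its gates as annotations gives a gadget $\mathrm{Verify}_s(y)$ of weight $O(s^{c_0})$, for a constant integer $c_0\ge1$. Put
$$c=c_0+2,\qquad a=\lceil cr/\varepsilon\rceil,\qquad t=t(s)=s^a.$$

Alice holds strings $\xi_0,\dots,\xi_{t-1}$ of length at most $s$. For bounded $s$ she can send her whole input, so assume that $s$ is large.

**Obtaining $E$.** Alice sends $s$. Bob finds the least $n$ such that $\mathrm{NRD}(n)\ge|\Gamma|(t+1)$. By Lemma 4, we have $r<n=O(t)$. By minimality,
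$$\mathrm{NRD}(n-1)<|\Gamma|(t+1).\tag{1}$$

By the pigeonhole principle, for some $R\in\Gamma$ there is a non-redundant set of $t+1$ $R$-constraints on $n$ variables. Bob deletes one of them. The remaining set $E=\{e_0,\dots,e_{t-1}\}$ is non-redundant, and the witness of the deleted constraint satisfies it.

Bob sends $R$ and $E$ to Alice. This message has length polynomial in $s$ and does not count towards the cost. In particular, we need no efficient construction of $E$.

**Composing the inputs.** Alice defines $g(e_i)=\hat\xi_i$ and builds the annotated instance
$$\mathrm{Select}(p)\ \wedge\ \mathrm{Look}_g(p,y)\ \wedge\ \mathrm{Verify}_s(y).$$
By Lemmas 7 and 8, the first two gadgets jointly accept exactly the pairs $(e_i,\hat\xi_i)$. So the instance is satisfiable if and only if some $\xi_i$ belongs to $L$.

Its weight is $O(n\log^2n+ns+s^{c_0})$. Since $n=O(s^a)$, we have $\log^2 n\le s$ for large $s$. Lemma 5 therefore converts it, for large $s$, into an equisatisfiable instance of $\mathrm{CSP}(\Gamma)$ with at most
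$$N=(n-1)s^c$$
variables. Alice and Bob run the assumed protocol on this instance.

**The cost.** By Lemma 4, inequality (1), and the choice of $a$,
$$\mathrm{NRD}(N)\le(rs^c)^r\,\mathrm{NRD}(n-1)=O(s^{cr}t)=O(t^{1+\varepsilon}).$$
The total cost is therefore
$$O(\log s)+O\big(t^{(1+\varepsilon)(1-\varepsilon)}\big)=O(t),$$
and Alice runs in polynomial time. By Fact B, $L\in\mathsf{coNP/poly}$. Hence $\mathsf{NP}\subseteq\mathsf{coNP/poly}$. ∎

## 6. Proof of Theorem 2

Brakensiek and Guruswami [BG25] introduced Gilmer's method into the study of non-redundancy, to prove that approximate sparsifiers exist. Here we use Gilmer's theorem to guide a search.

Fix $n$ variables. Let $U$ be the set of all $\Gamma$-constraints on them, and put $M=|U|\le|\Gamma|n^r$ and $d=\mathrm{NRD}(n)$. For $J\subseteq U$, let $\mathrm{cl}(J)$ be the set of constraints satisfied by every solution of $J$. This is a closure operator. Hence $U$ is closed, and the intersection of two closed sets is closed.

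Deleting implied constraints one at a time shows that every closed set is the closure of a non-redundant set. So there are at most $(M+1)^d$ closed sets.

**A query procedure.** Let $I\subseteq U$ be Alice's input. We first describe a procedure that asks queries of the form "is $e\in I$?" and receives few positive answers. It maintains sets $J\subseteq I\subseteq W$, initially $J=\emptyset$ and $W=U$. Consider the family
$$\mathcal F=\{W\setminus C: C\text{ closed},\ J\subseteq C\}.$$
It is union-closed and contains $\emptyset$.

If $\mathcal F=\{\emptyset\}$, the procedure stops. In this case $J\subseteq I\subseteq W\subseteq\mathrm{cl}(J)$, so $I$ and $J$ have the same solutions.

Otherwise, Fact C gives an element $e$ that lies in at least $|\mathcal F|/100$ members of $\mathcal F$. Necessarily $e\in W\setminus J$. The procedure queries the first such $e$ in a fixed order of $U$.

* If $e\in I$, it adds $e$ to $J$. The new family consists of the members of $\mathcal F$ that avoid $e$, so its size is at most $0.99|\mathcal F|$.
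* If $e\notin I$, it removes $e$ from $W$. The new family is $\{S\setminus\{e\}:S\in\mathcal F\}$, which is no larger than $\mathcal F$.

Each query shrinks $W\setminus J$, so there are at most $M$ queries. Initially $|\mathcal F|\le(M+1)^d$, so there are $O(d\log M)$ positive answers.

**The protocol.** Alice sends $n$, and Bob simulates the procedure in rounds. In each round he sends the entire list of queries that the procedure would make from its current state if every further answer were negative. Alice replies with the position of the first listed constraint that belongs to $I$, or says that there is none. This gives Bob the true answers up to that position, or to the whole list.

Each reply has $O(\log M)$ bits, and every round except the last yields a positive answer. The cost is therefore $O(d\log^2n)$. Each list has at most $M$ entries, so Alice runs in polynomial time. At the end, Bob tells her whether $J$ is satisfiable. ∎

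## 7. Proof of Theorem 3

A minimally unsatisfiable instance is non-redundant, which gives the upper bound.

For the lower bound, let $n$ be large. As in Section 5, there is a satisfiable non-redundant set $E$ of constraints on $n$ variables, all using the same relation, with
$$|E|\ge\mathrm{NRD}(n)/|\Gamma|-1.$$
For $F\subseteq E$, consider the annotated instance
$$\mathrm{Select}(p)\wedge\mathrm{Test}_F(p,u)\wedge(u=1).$$
By Lemmas 6 and 8, it is unsatisfiable if and only if $F=E$.

Only the copy of $F$ in the last test depends on $F$. Lemma 5 therefore gives a set $G$ of $\Gamma$-constraints and $\Gamma$-constraints $\tilde e$ for $e\in E$, all on at most $Kn\log^2n$ variables for a constant $K\ge 1$, such that
$$G\cup\{\tilde e:e\in F\}\text{ is unsatisfiable}\iff F=E.\tag{2}$$
Here $G$ includes the images of the ordinary constraints of $\mathrm{Select}$.

By (2), the constraints $\tilde e$ are distinct, and every unsatisfiable subset of $G\cup\{\tilde e:e\in E\}$ contains all of them. A minimal unsatisfiable subset thus has at least $|E|$ constraints.

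Given a large $N$, take $n=\lfloor N/(K\log^2N)\rfloor$. The construction then uses at most $N$ variables, and Lemma 4 gives $|E|=\Omega(\mathrm{NRD}(N)/\log^{2r}N)$. ∎

Sharma and Velusamy [SV26] relate non-redundancy to the space needed to decide satisfiability in one pass over a stream of constraints. For projective cores, (2) gives a bound for any number of passes. We allow constraints to repeat in the stream.

**Corollary 9.** *If $\Gamma$ is a projective core, every randomized $P$-pass streaming algorithm that decides $\mathrm{CSP}(\Gamma)$ with error at most $1/3$ uses $\Omega\big(\mathrm{NRD}(n)/(P\log^{2r}n)\big)$ bits of space.*

*Proof.* Given $X,Y\subseteq E$, stream $G$, then the $\tilde e$ with $e\notin X$, and then the $\tilde e$ with $e\notin Y$. By (2), the result is unsatisfiable exactly when $X\cap Y=\emptyset$. An algorithm with space $S$ thus solves two-party set disjointness on $E$ with $O(PS)$ bits of communication. That problem requires $\Omega(|E|)$ bits [KS92]. ∎

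## 8. Consequences for kernels

All compression lower bounds in this section assume $\mathsf{NP}\not\subseteq\mathsf{coNP/poly}$ and hold for every $\varepsilon>0$.

### Boolean relations beyond the OR criterion

Brakensiek, Guruswami and Putterman [BGP26] study the relations
$$R_{317}=\{0000,0001,0010,0011,0100,0101,1000,1001,1110\},$$
$$R_{299}=\{0000,0001,0010,0011,0100,0101,1000,1110,1111\}.$$
They prove that the non-redundancies are $\Theta(n^3)$ and $n^{3-o(1)}$, respectively. Neither relation yields the ternary OR by substituting constants and literals. So the criterion of [CJP20], applied to these relations, gives only exponent 2.

**Corollary 10.** *An NP-hard Boolean CSP whose language contains $R_{317}$ or $R_{299}$ has no compression of size $O(n^{3-\varepsilon})$. The exponent 3 is tight if all its relations have arity at most four and no four-ary relation has exactly one falsifying tuple.*

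*Proof.* The lower bound follows from Theorem 1. Under the additional hypothesis, [CJP20] gives a kernel with $O(n^3)$ constraints. ∎

The paper [BCG+26] exhibits a Boolean relation $R_2$ whose non-redundancy lies between $\Omega(n^{11/5})$ and $n^{13/5}\log^{O(1)}n$. Add the 1-in-3 relation, which is NP-hard and has linear non-redundancy. By Theorem 1, the resulting Boolean CSP has no kernel of size $O(n^{11/5-\varepsilon})$. By Theorems 1 and 2, its optimal protocol exponent lies in $[11/5,13/5]$ and so is not an integer.

### A class with matching kernels

Call a relation $R$ *tractable with constants* if the CSP over $R$ and all singleton unary relations is in $\mathsf P$. Boolean examples are the Horn, dual Horn, bijunctive and affine relations.

Call $R$ *linear* if it is the solution set of a rational linear equation in the indicators $[x_i=d]$, $d\in D$. Any set of linear constraints on $n$ variables can be reduced in polynomial time to an equivalent subset of size at most $qn+1$, by keeping a basis of the equations (as in [JP19]).

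**Corollary 11.** *Let $\Gamma$ be a projective core in which each relation is linear or tractable with constants. Then $\mathrm{CSP}(\Gamma)$ has a kernel with $O(\mathrm{NRD}(n))$ constraints, and no compression of size $O(\mathrm{NRD}(n)^{1-\varepsilon})$.*

*Proof.* Reduce the linear constraints to a basis. For each other relation $R$, repeatedly delete an $R$-constraint implied by the remaining $R$-constraints. Implication can be tested in polynomial time: fix the variables of the constraint in each of the boundedly many ways that violate it, and test satisfiability. At most $qn+1+|\Gamma|\,\mathrm{NRD}(n)=O(\mathrm{NRD}(n))$ constraints remain. The lower bound is Theorem 1. ∎

### Arbitrary languages

Every language can be made a projective core at only a linear cost in non-redundancy. Let $\Lambda_D$ consist of the linear relations
$$T_{A,B,C}=\{(x,y,z)\in D^3:[x\in A]+[y\in B]+[z\in C]=1\},\qquad A,B,C\subseteq D.$$

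**Proposition 12.** *For every $\Gamma$, the language $\Gamma\cup\Lambda_D$ is a projective core, and*
$$\mathrm{NRD}_\Gamma(n)\le\mathrm{NRD}_{\Gamma\cup\Lambda_D}(n)\le\mathrm{NRD}_\Gamma(n)+qn+1.$$

*Proof.* The inequalities follow from the basis argument above.

Let $f$ be a $k$-ary polymorphism of $\Lambda_D$. Suppose $x,y\in D^k$ and $A,B\subseteq D$ satisfy $\{i:x_i\in A\}=\{i:y_i\in B\}$. Preservation of $T_{A,D\setminus B,\emptyset}$ gives $[f(x)\in A]=[f(y)\in B]$. So there is a $\{0,1\}$-valued function $\mu$ on the subsets of $\{1,\dots,k\}$ such that
$$[f(x)\in A]=\mu(\{i:x_i\in A\})$$
for all $x$ and $A$.

Preservation of $T_{\{1\},\{1\},\{1\}}$ gives $\mu(S_1)+\mu(S_2)+\mu(S_3)=1$ for every partition of $\{1,\dots,k\}$ into three possibly empty parts. It follows that $\mu(\emptyset)=0$, that $\mu$ is additive on disjoint sets, and that its total mass is 1. Hence there is an index $i$ with $\mu(S)=[i\in S]$ for all $S$. Taking $A=\{x_i\}$ gives $f(x)=x_i$. ∎

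Our bounds can be tight even when the exponent is unknown. For $k\ge3$, let $\gamma_k(n)$ be the maximum number of edges in a bipartite graph with $n$ vertices on each side and no cycle shorter than $2k$. Determining its growth is the Erdős girth problem, which is open for $k=5$, for example.

We follow the construction relating girth to non-redundancy in [BGJLW25]. Let $D=\{0,\dots,2k-1\}$, and define
$$P=\{(a,b)\in D^2:a\text{ even},\ |a-b|=1\},\qquad Q=P\cup\{(0,2k-1)\},$$
$$S_k=(P\times\{0\})\cup(Q\times\{1\}).$$

**Corollary 13.** *$\mathrm{CSP}(\{S_k\}\cup\Lambda_D)$ has a kernel with $O(n\gamma_k(n))$ constraints, and no compression of size $O((n\gamma_k(n))^{1-\varepsilon})$.*

*Proof.* For the kernel, reduce the $\Lambda_D$-constraints to a basis. For each ordered pair $(x,y)$ occurring in a constraint $S_k(x,y,z)$, keep one such constraint. For each variable $z$, form the bipartite graph on two copies of the variable set with an edge $xy$ for each constraint $S_k(x,y,z)$. Greedily choose a maximal subgraph $H_z$ with no cycle shorter than $2k$, and keep its constraints as well. In total we keep $O(n^2+n\gamma_k(n))=O(n\gamma_k(n))$ constraints.

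Suppose an assignment satisfies the kept constraints but violates a discarded constraint $S_k(x,y,z)$. The kept constraints force $(x,y)\in Q$ and $z\in\{0,1\}$. Hence $(x,y,z)=(0,2k-1,0)$. By maximality, $H_z$ contains a path from $x$ to $y$ of length less than $2k-1$. Since $z=0$, the value changes by exactly one along each edge of this path, a contradiction.

For the lower bound, let $H$ be an extremal graph with sides $X$ and $Y$, and let $Z$ be a set of $n$ further variables. Impose $S_k(x,y,z)$ for all edges $xy$ of $H$ and all $z\in Z$. A witness for $S_k(x,y,z)$ is as follows. Set $z=0$ and set the rest of $Z$ to $1$. Give each vertex of $H$ its distance from $x$ in $H-xy$, capped at $2k-2$ on $X$ and at $2k-1$ on $Y$. The edge $xy$ receives $(0,2k-1)$, and every other edge receives a pair in $P$.

Thus $\mathrm{NRD}(3n)\ge n\gamma_k(n)$, and Lemma 4 gives $\mathrm{NRD}(n)=\Omega(n\gamma_k(n))$. Now apply Proposition 12 and Theorem 1. ∎

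### NP-hardness alone does not suffice on larger domains

**Proposition 14.** *There is a language on $\{0,1,2\}$, containing all singleton unary relations, whose non-redundancy is $\Omega(n^2)$ and whose CSP is NP-hard but has a kernel with $O(n)$ constraints.*

*Proof.* Take the three singleton relations together with
$$T=\{(1,0,0),(0,1,0),(0,0,1)\},\qquad B=\{(1,1),(1,2),(2,1)\}.$$
The relation $T$ makes the CSP NP-hard. Imposing $B$ once on each unordered pair of variables gives a non-redundant instance. The witness for a pair assigns $2$ to that pair and $1$ to all other variables.

For the kernel, call a variable *pinned* if it has the unary constraint $\{2\}$. If both arguments of some $B$-constraint are pinned, output a fixed unsatisfiable instance. Otherwise, delete all $B$-constraints and impose $x=1$ on every unpinned variable $x$ that occurred in one.

Every solution of the new instance solves the old one. Conversely, in a solution of the old instance, each such $x$ has value $1$ or $2$. If its value is $2$, then it occurs only in $B$-constraints and can be changed to $1$. So the two instances are equisatisfiable.

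Finally, $T$ is linear, being defined by $x+y+z=1$ over the integers. Its constraints can therefore be reduced to $O(n)$. ∎
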